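\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[2D EULER: HOMOCLINIC ORBITS]{SMOOTH HOMOCLINIC ORBITS\\ FOR THE 2D EULER EQUATION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct nonstationary $C^\infty$ solutions of the 2D Euler equation that converge, with all their derivatives, to the same steady vortex as $t\to-\infty$ and as $t\to+\infty$. They exist in every planar domain, and they accumulate at every smooth circular flow in the $H^s$ vorticity norm for $s<3$. In the whole plane we also obtain heteroclinic cycles in the Schwartz class.
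\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

The motion of an ideal fluid in a two-dimensional domain $D$ is governed by
\begin{equation}\label{euler}
\pa_t u+(u\cdot\nabla)u=-\nabla p,\qquad \nabla\cdot u=0,\qquad u\cdot n\big|_{\pa D}=0.
\end{equation}
The vorticity $\omega=\curl u$ satisfies
\begin{equation}\label{vort}
\pa_t\omega+u\cdot\nabla\omega=0.
\end{equation}
We identify $\R^2$ with $\C$. The simplest steady solutions are the circular flows
\begin{equation}\label{circular}
u_*(z)=i\,\Omega(|z|)\,z,\qquad \omega_*(z)=Z(|z|),\qquad Z(r)=2\Omega(r)+r\Omega'(r).
\end{equation}

Can a smooth solution leave a steady state and come back to it? We call a nonstationary smooth solution, defined for all $t\in\R$, a \emph{homoclinic orbit} of the steady flow $u_*$ if
\[
\lim_{t\to\pm\infty}\|u(t)-u_*\|_{C^k}=0\qquad\text{for every }k\geq0.
\]
Such a solution relaxes in both time directions without losing any enstrophy to small scales. We show that homoclinic orbits exist. In its simplest form, the result reads as follows.

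\begin{theorem}\label{thmbasic}
Let $D$ be a planar domain, a periodic channel or a flat torus. There are a steady solution $u_*$ and a nonstationary solution $u\in C^\infty(D\times\R)$ of \eqref{euler}, both supported in a fixed closed disc contained in $D$, such that
\[
\|u(t)-u_*\|_{C^k(D)}\leq\frac{C_k}{\log(2+|t|)}\qquad\text{for all }t\in\R\text{ and }k\geq0.
\]
\end{theorem}

More precise statements are proved in Sections \ref{s:main} and \ref{s:plane}.
\begin{itemize}
\item The flow $u_*$ has an infinite-dimensional family of homoclinic orbits, which includes orbits that stay arbitrarily close to $u_*$ for all time (Theorem \ref{thm:detail}).
\item Homoclinic orbits accumulate at rigid rotation in $C^\infty$. In the $H^s$ vorticity norm, they accumulate at every smooth circular flow if $s<3$, and at the Poiseuille flow if $s<3/2$ (Theorem \ref{thm:distance}). For orbits with a circular limit, the exponent $3$ cannot be raised (Proposition \ref{p:sharp}).
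\item In $\R^2$, every smooth compactly supported steady flow has an arbitrarily small steady perturbation that is joined to a prescribed translate of itself by a heteroclinic cycle (Theorem \ref{thm:hetero}). There is also a Schwartz solution that is recurrent but not precompact (Theorem \ref{thm:recurrent}).
\end{itemize}

\subsection{Motivation and background}

Connecting orbits are, together with equilibria and periodic orbits, the basic objects in the phase portrait of a Hamiltonian system. For \eqref{euler} there is by now a large supply of steady states, traveling waves, and periodic and quasi-periodic solutions; see for instance \cite{LZ1,CL,HHR,BHM,CF,EPT}. Much less is known about connections. Their existence was conjectured by Li for a particular steady flow on the torus and is listed as an open problem in \cite{Li}. To our knowledge, no homoclinic orbit with finite energy and bounded vorticity was known for any steady flow, even with convergence required only in the $L^2$ norm of the vorticity.

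The closest results are of three kinds. First, Lin and Zeng \cite{LZ2} constructed stable and unstable manifolds of linearly unstable flows. These give strong convergence in one time direction. Second, nonlinear inviscid damping \cite{BM,IJ,MZ} applies in both time directions, but it works by mixing, and the vorticity is only shown to converge weakly. Third, Kida's elliptical vortex patch in a linear background flow \cite{Kida} obeys an ordinary differential equation with separatrix loops. There the vorticity is discontinuous, the energy is infinite, and the strain is imposed from infinity.

The difficulty is that the linearized equation has infinitely many neutral directions. An orbit that leaves along the unstable manifold is expected to excite them, so that a return requires infinitely many conditions. Our orbits do not come from a hyperbolic eigenvalue. They are superpositions of undamped oscillations, and they decay because the frequencies are distributed according to a singular measure whose Fourier transform vanishes at infinity.

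The question is also related to the conjectures of \v{S}ver\'ak and Shnirelman for bounded domains; see \cite{Sh,DE} and the recent discussion in \cite{EFN}. Shnirelman's conjecture predicts that weak limits of $\omega(t)$ as $t\to\infty$ generate orbits that are precompact in $L^2$, which makes it important to know what precompact orbits look like. Theorem \ref{thmbasic} shows that a complete orbit can be precompact in $C^\infty$ and recurrent in neither time direction. Theorem \ref{thm:recurrent} shows that the literal whole-plane analogue of the conjecture is false. For scale-invariant solutions, which have infinite energy, orbits with large limit sets were constructed by Suleiman \cite{Su}.

\begin{remark}
We do not settle Li's conjecture for his particular steady flow, nor the conjectures of \v{S}ver\'ak and Shnirelman in bounded domains. Our steady flows are built for the purpose, and they are not analytic.
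\end{remark}

\subsection{Tools and ideas behind the proof}

\textit{Step 1: Circular level curves.} A compactly supported circular vortex can be carried by a region of fluid in rigid motion. This is the principle behind the gluing constructions of Crouseilles and Faou \cite{CF} and of Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT}. We nest infinitely many such vortices. The vorticity is then constant on moving circles, and the circle of radius $a$ is centered at
\begin{equation}\label{cintro}
c(a,t)=\int_a^\infty h(s)\,e^{i\Omega(s)t}\,ds .
\end{equation}
Here $h$ is any small function supported on a closed set $K$ where all derivatives of $\Omega$ vanish. Displacing the circles is a nonlinear version of the angular mode $m=1$, whose linearized evolution was solved explicitly by Smith and Rosenbluth \cite{SR}. Describing a solution by its level curves, and flattening a profile on a thin set to make room for new motions, are devices used by Castro and Lear \cite{CL} for traveling waves.

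\medskip
\textit{Step 2: A Cantor set of frequencies.} If $K$ is a countable union of intervals, then \eqref{cintro} is almost periodic. We take instead a Cantor set $K$ of positive length. Then $c(a,\cdot)$ is the Fourier transform of a measure carried by $\Omega(K)$. By Sard's theorem $\Omega(K)$ is a null set, so the Riemann--Lebesgue lemma does not apply.

\medskip
\textit{Step 3: Fourier decay.} Singular measures with decaying Fourier transform go back to Menshov, and Salem \cite{Salem} obtained them by a random construction; see the survey \cite{Lyons}. We need one that is the image of Lebesgue measure on $K$ under a $C^\infty$ function that is flat on $K$. We use random digits, as Salem did. About $n^5$ digits at the $n$-th step control an exponentially long range of frequencies. The amplitudes can therefore decrease like $e^{-n^2}$, while the gaps of $K$ shrink only like $e^{-Cn\log n}$, and this gives smoothness.

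\medskip
\textit{Step 4: The whole plane.} When $K$ is unbounded, the measure can have infinite mass near the frequency $\nu=0$. We make it imitate $d\nu/\nu$, whose Fourier transform has different limits at $\pm\infty$.

\subsection{Organization}
Section \ref{s:form} defines the velocity fields. Section \ref{s:reg} shows that they are smooth solutions of \eqref{euler}. The profile $\Omega$ is built in Section \ref{s:profile}. Section \ref{s:main} contains the results on homoclinic orbits, and Section \ref{s:plane} those in the whole plane.

\section{Formulation of the problem}\label{s:form}

We work in $\R^2$ and transfer the solutions to other domains afterwards. The Schwartz space $\cS$ is endowed with the norms
\[
\|V\|_k=\sup_{z}\,(1+|z|)^k\sum_{j\leq k}|\nabla^jV(z)|.
\]
A pair $(\Omega,K)$ is \emph{admissible} if the following hold:
\begin{itemize}
\item $K\subset(0,\infty)$ is nonempty and closed in $\R$;
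\item $z\mapsto\Omega(|z|)$ is a real Schwartz function;
\item $\Omega^{(j)}=0$ on $K$ for every $j\geq1$.
\end{itemize}
The connected components $J$ of $(0,\infty)\setminus K$ are called \emph{gaps}. We set
\[
\cB_K=\{h\in L^\infty((0,\infty);\C)\,:\, h=0\text{ off }K,\ \|h\|_{L^\infty}\leq 1/2\}.
\]

\subsection{The moving circles}
Given $h\in\cB_K$ and $c_0\in\C$, define for $a\geq0$ and $t\in\R$
\begin{equation}\label{defc}
c(a,t)=c_0-\int_0^a h(s)\,ds+\int_a^\infty h(s)\big(e^{i\Omega(s)t}-1\big)\,ds .
\end{equation}
The last integral converges because $\Omega\in L^1$. If $K$ is compact and $c_0=\int h$, this is \eqref{cintro}. In all cases,
\begin{equation}\label{propc}
c(a,t)-c(b,t)=\int_a^b h\,e^{i\Omega t}\,ds,\qquad
\pa_t^l c(a,t)=\int_a^\infty (i\Omega)^l h\,e^{i\Omega t}\,ds\quad(l\geq1).
\end{equation}
Thus $c(\cdot,t)$ is $\frac12$-Lipschitz, and it takes a constant value $c_J(t)$ on each gap $J$. Let
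\[
\Gamma_a(t)=\{z\,:\,|z-c(a,t)|=a\}.
\]

\begin{lemma}\label{l:nested}
For each $t$, every point $z$ lies on exactly one $\Gamma_a(t)$ with $a\geq0$. For this $a$, we have $|z-c(s,t)|<s$ if and only if $s>a$.
\end{lemma}
\begin{proof}
The function $s\mapsto s-|z-c(s,t)|$ is continuous, is nonpositive at $s=0$, and increases with slope at least $1/2$.
\end{proof}

\subsection{The velocity field}
To each gap we attach the circular vortex
\[
V_J(z)=-i\,g_J(|z|)\,z,\qquad g_J(r)=\int_{J\cap(r,\infty)}\Omega'(s)\,ds.
\]
It rotates rigidly for $|z|\leq\inf J$ and vanishes for $|z|\geq\sup J$. Since $\Omega'=0$ on $K$, we have $\sum_JV_J=i\Omega(|z|)z$. Our solution is obtained by moving each of these vortices:
\begin{equation}\label{defu}
u(z,t)=\sum_J V_J\big(z-c_J(t)\big).
\end{equation}

\section{Regularity and the Euler equation}\label{s:reg}

Throughout this section $(\Omega,K)$ is admissible and $h\in\cB_K$.

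\subsection{Convergence of the series}

\begin{lemma}\label{l:reg}
Each $V_J$ is smooth, and
\begin{equation}\label{summable}
\sum_J(1+\inf J)^l\,\|V_J\|_k<\infty\qquad\text{for all }k,l\geq0.
\end{equation}
Moreover:
\begin{enumerate}
\item the field \eqref{defu} belongs to $C^\infty(\R;\cS)$ and can be differentiated term by term;
\item if $b^n_J\to b_J$ in $\C$ for every $J$, and $|b_J^n|\leq C(1+\inf J)$, then $\sum_JV_J(\cdot-b^n_J)\to\sum_JV_J(\cdot-b_J)$ in $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $(0,\infty)$ we have $g_J'=-\Omega'\one_J$. This function is smooth, because all derivatives of $\Omega$ vanish at the endpoints of $J$ that lie in $(0,\infty)$. They also tend to zero at infinity. Hence
\begin{equation}\label{gbound}
|g_J^{(j)}(r)|\leq\int_{J\cap(r,\infty)}|\Omega^{(j+1)}(s)|\,ds\qquad\text{for } j\geq0,\ r>0.
\end{equation}
For the first gap $J=(0,\min K)$, the field $V_J$ has compact support and equals $i(\Omega(|z|)-\Omega(\min K))z$ near the origin, so it is smooth. For every other gap, $g_J$ is constant on $[0,\min K]$. The chain rule and \eqref{gbound} then give
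\[
(1+\inf J)^l\|V_J\|_k\leq C\sum_{j=1}^{k+1}\int_J(1+s)^{k+l+1}|\Omega^{(j)}(s)|\,ds,
\]
with $C$ depending only on $k$ and $\min K$. Summing over the disjoint gaps proves \eqref{summable}.

Translations act continuously on $\cS$, and $\|V(\cdot-b)\|_k\leq(1+|b|)^k\|V\|_k$. So (2) follows from \eqref{summable} by dominated convergence. By \eqref{propc},
\begin{equation}\label{cgrowth}
|c_J(t)|\leq|c(0,t)|+\tfrac12\inf J,
\end{equation}
and each $\pa_t^lc_J$ with $l\geq1$ is bounded uniformly in $J$ and $t$. Therefore \eqref{defu} and all its termwise time derivatives converge in $\cS$, locally uniformly in $t$. This proves (1).
\end{proof}

\subsection{From the circles to the Euler equation}

\begin{lemma}\label{l:oncircle}
Let $u$ be given by \eqref{defu}, and let $z\in\Gamma_a(t)$. With $Z$ as in \eqref{circular},
\begin{align}
u(z,t)&=\pa_tc(a,t)+i\Omega(a)\big(z-c(a,t)\big),\label{ucircle}\\
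\nabla\omega(z,t)&=Z'(a)\,\frac{z-c(a,t)}{a},\label{gradcircle}\\
\pa_t\omega(z,t)&=-\pa_tc(a,t)\cdot\nabla\omega(z,t).\label{dtcircle}
\end{align}
The right side of \eqref{gradcircle} is understood to be zero if $a=0$.
\end{lemma}

\begin{proof}
Since $\Omega'=0$ on $K$ and $c=c_J$ on $J$, the definition of $u$ and Lemma \ref{l:nested} give
\begin{align*}
u(z,t)&=-i\int_0^\infty\Omega'(s)\big(z-c(s,t)\big)\one_{\{|z-c(s,t)|<s\}}\,ds\\
&=-i\int_a^\infty\Omega'(s)\big(z-c(s,t)\big)\,ds .
\end{align*}
Write $z-c(s,t)=z-c(a,t)+\int_a^s h(\sigma)e^{i\Omega(\sigma)t}d\sigma$. By Fubini's theorem,
\[
u(z,t)=i\Omega(a)\big(z-c(a,t)\big)+\int_a^\infty i\Omega(\sigma)h(\sigma)e^{i\Omega(\sigma)t}\,d\sigma .
\]
The last integral is $\pa_tc(a,t)$, which proves \eqref{ucircle}.

The function $W_J=\curl V_J=-(2g_J+rg_J')$ is radial, and its radial derivative is $(3\Omega'+r\Omega'')\one_J=Z'\one_J$. Hence $\nabla W_J(z-c_J(t))$ vanishes unless $r=|z-c_J(t)|$ belongs to $J$. In that case $z\in\Gamma_r(t)$, so $r=a$. Now differentiate $\omega=\sum_JW_J(z-c_J(t))$ in $z$ or in $t$. If $a$ lies in a gap, only that gap contributes, and we obtain \eqref{gradcircle} and \eqref{dtcircle}. If $a\in K\cup\{0\}$, no gap contributes, and both sides of these identities vanish.
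\end{proof}

\begin{proposition}\label{p:solution}
The field \eqref{defu} solves the Euler equation in $\R^2\times\R$.

Suppose in addition that $\Omega=0$ on $[0,a_0]$ for some $0<a_0\leq\min K$. If $v$ is a smooth steady solution supported in $\{|z|<a_0\}$, then $u(z,t)+v(z-c(0,t))$ is also a solution.
\end{proposition}

\begin{proof}
Each $V_J$ is divergence free. By Lemma \ref{l:oncircle}, at a point $z\in\Gamma_a(t)$ we have
\[
\pa_t\omega+u\cdot\nabla\omega=\big[i\Omega(a)(z-c(a,t))\big]\cdot\nabla\omega=0,
\]
because $\nabla\omega$ is parallel to $z-c(a,t)$. So $\pa_tu+(u\cdot\nabla)u$ is curl free in $\R^2$, and is therefore a gradient.

For the second statement, consider the disc $B(t)=\{|z-c(0,t)|<a_0\}$, which is the union of the circles $\Gamma_a(t)$ with $a<a_0$. By \eqref{ucircle}, $u=\pa_tc(0,t)$ in $B(t)$. There the total velocity is $\pa_tc(0,t)+v(z-c(0,t))$ and the total vorticity is $(\curl v)(z-c(0,t))$, so \eqref{vort} holds because $v$ is steady. Near any point outside $B(t)$, the added term vanishes.
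\end{proof}

\section{Construction of the profile}\label{s:profile}

\subsection{The digits}
We use Hoeffding's inequality \cite{Hoe}: if $Y_1,\dots,Y_N$ are independent random variables with values in $[-1,1]$, then their average differs from its expectation by at least $\delta$ with probability at most $2e^{-N\delta^2/2}$.

\begin{lemma}\label{l:digits}
Let $n\geq1$, $N_n=40n^5$ and $L_n=(n+1)^2e^{2n+1}$. There are points $x_{n,1},\dots,x_{n,N_n}\in[-1,1]$ such that the function
\[
\phi_n(\tau)=\frac1{N_n}\sum_{j=1}^{N_n}e^{i\tau x_{n,j}}
\]
satisfies
\begin{equation}\label{digits}
\Big|\phi_n(\tau)-\frac{\sin\tau}{\tau}\Big|\leq\frac3{n^2}\qquad\text{for }|\tau|\leq L_n .
\end{equation}
\end{lemma}

\begin{proof}
Choose the points independently and uniformly in $[-1,1]$, so that $\phi_n(\tau)$ has expectation $\sin\tau/\tau$. Apply Hoeffding's inequality to the real and imaginary parts. For fixed $\tau$, the difference in \eqref{digits} has modulus at least $n^{-2}$ with probability at most $4e^{-N_n/(4n^4)}=4e^{-10n}$.

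The grid $n^{-2}\mathbb{Z}\cap[-L_n,L_n]$ has at most $3n^2L_n$ points, and
\[
12n^2(n+1)^2e^{2n+1}e^{-10n}<1.
\]
So for some choice of points the difference is less than $n^{-2}$ on the whole grid. The difference is $2$-Lipschitz in $\tau$, and \eqref{digits} follows.
\end{proof}

\subsection{The Cantor set}
For homoclinic orbits only the case $m=1$ of the next result is needed. The dependence on $m$ is used in Section \ref{s:plane}.

\begin{proposition}\label{p:cantor}
For every integer $m\geq1$ there are a compact set $K_m\subset[\frac14,\frac34]$ of measure $\frac14$ and a real function $\Theta_m\in C^\infty(\R)$, supported in $[\frac14,\frac34]$, with the following properties.
\begin{enumerate}
\item $\Theta_m^{(j)}=0$ on $K_m$ for all $j\geq1$.
\item $|\Theta_m|\leq2$, and $\|\Theta_m\|_{C^k}\leq C_km^{5k}$ with $C_k$ independent of $m$.
\item For every interval $E$ and every $t\in\R$,
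\[
\Big|\int_{K_m\cap E}e^{it\Theta_m(s)}\,ds\Big|\leq\frac{C(m)}{\log(2+|t|)}.
\]
\item For every $t\in\R$,
\[
\Big|4\int_{K_m}e^{it\Theta_m(s)}\,ds-\frac{\sin t}{t}\Big|\leq\frac5{m^2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\underline{The set.} Let $P_{m-1}=1$ and $P_n=N_m\cdots N_n$ for $n\geq m$. For each $n\geq m-1$ we define $P_n$ closed intervals \emph{of level $n$}, each of length
\[
\ell_n=\frac{1+2^{m-1-n}}{4P_n}.
\]
The only interval of level $m-1$ is $[\frac14,\frac34]$. To pass from level $n-1$ to level $n$, divide each interval into $N_n$ equal parts, and keep in each part the concentric closed interval of length $\ell_n$. This leaves on each side a margin of length
\[
\delta_n=\frac12\Big(\frac{\ell_{n-1}}{N_n}-\ell_n\Big)=\frac{2^{m-n}}{16P_n}.
\]
Let $K_m$ be the set of points that lie in an interval of every level. For an interval $I$ of level $n$,
\begin{equation}\label{equalmass}
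|K_m\cap I|=\lim_{n'\to\infty}\frac{P_{n'}}{P_n}\,\ell_{n'}=\frac1{4P_n}.
\end{equation}
In particular $|K_m|=\frac14$.

\medskip
\underline{The function.} For $n\geq m$ we define a smooth function $\xi_n$ with one cutoff for each interval of level $n$. If the interval is the $j$-th one inside its parent, then $\xi_n=x_{n,j}$ on its $\delta_n/3$-neighborhood. Outside the $2\delta_n/3$-neighborhoods, which are disjoint, $\xi_n=0$. We can arrange that $|\xi_n|\leq1$ and $\|\xi_n\|_{C^k}\leq C_k\delta_n^{-k}$. Set
\[
\Theta_m=\sum_{n\geq m}\rho_n\xi_n,\qquad \rho_n=e^{m^2-n^2}.
\]
For $n=m+l$ we have $\rho_n=e^{-2ml-l^2}$. Hence
\begin{equation}\label{tail}
|\Theta_m-\xi_m|\leq e^{-2m}\sum_{l\geq1}e^{-l^2}\leq e^{-2m},
\end{equation}
and $|\Theta_m|\leq2$. Since $n\leq m(1+l)$, we also have $\delta_n^{-1}\leq8\big(80m^5(1+l)^5\big)^{l+1}$. Therefore
\[
\sum_{n\geq m}\rho_n\delta_n^{-k}\leq 8^km^{5k}\sum_{l\geq0}\big(m^{5k}e^{-2m}\big)^l\big(80(1+l)^5\big)^{k(l+1)}e^{-l^2}\leq C_km^{5k},
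\]
because $m^{5k}e^{-2m}$ is bounded independently of $m$. So the series converges in every $C^k$, and (2) holds. Each $\xi_n$ is locally constant near $K_m$, which gives (1).

\medskip
\underline{The Fourier transform.} Let $n\geq m$, and let $I$ be an interval of level $n-1$. Endow $K_m\cap I$ with normalized Lebesgue measure. On this probability space $\xi_m,\dots,\xi_{n-1}$ are constant. By \eqref{equalmass}, the variables $\xi_n,\xi_{n+1},\dots$ are independent, and $\xi_n$ has characteristic function $\phi_n$. Thus
\[
\Big|\int_{K_m\cap I}e^{it\Theta_m}\,ds\Big|\leq|K_m\cap I|\,|\phi_n(\rho_nt)|.
\]
The numbers $T_n=n^2/\rho_n$ increase from $T_m=m^2$ to infinity. If $T_n\leq|t|\leq T_{n+1}$, then $n^2\leq\rho_n|t|\leq L_n$, and \eqref{digits} gives $|\phi_n(\rho_nt)|\leq4/n^2$. So
\begin{equation}\label{cylinder}
\Big|\int_{K_m\cap I}e^{it\Theta_m}\,ds\Big|\leq\frac4{n^2}\,|K_m\cap I|\qquad\text{for } T_n\leq|t|\leq T_{n+1}.
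\end{equation}

An interval $E$ meets at most two intervals of level $n-1$ without containing them. For $t$ in the same range, we deduce
\[
\Big|\int_{K_m\cap E}e^{it\Theta_m}\,ds\Big|\leq\frac1{n^2}+\frac1{2P_{n-1}}\leq\frac{C(m)}{n^2}.
\]
In this range $\log(2+|t|)\leq Cn^2$. This proves (3) for $|t|\geq m^2$, and for smaller $|t|$ it is trivial.

For $|t|\geq m^2$, property (4) follows by summing \eqref{cylinder} over $I$ and using $|\sin t/t|\leq m^{-2}$. For $|t|\leq m^2$, the bounds \eqref{tail} and \eqref{digits} show that the left side of (4) is at most $m^2e^{-2m}+3m^{-2}\leq4m^{-2}$.
\end{proof}

\section{The main theorem}\label{s:main}

\begin{theorem}\label{thm:detail}
Let $(\Omega,K)$ be admissible, with $K$ compact and of positive measure. Assume that
\[
M(t)=\sup_{E\text{ interval}}\Big|\int_{K\cap E}e^{i\Omega(s)t}\,ds\Big|\longrightarrow0\qquad\text{as }|t|\to\infty .
\]
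Let $u_*=i\Omega(|z|)z$. For $h\in\cB_K$, let $u_h$ be the smooth solution \eqref{defu} with centers \eqref{cintro}. Then:
\begin{enumerate}
\item $u_h(z,t)=u_*(z)$ for $|z|\geq\max K$.
\item For every $k$, we have $\sup_t\|u_h(t)-u_*\|_{C^k}\leq C_k\|h\|_{L^1}$, and $\|u_h(t)-u_*\|_{C^k}\to0$ as $t\to\pm\infty$. If $h=\sigma\one_K$, then $\|u_h(t)-u_*\|_{C^k}\leq C_k|\sigma|M(t)$.
\item The map $h\mapsto u_h(0)$ is injective on $\cB_K$.
\end{enumerate}
In particular, $u_h$ is a homoclinic orbit of $u_*$ for every nonzero $h\in\cB_K$.
\end{theorem}

\begin{proof}
For $a\geq\max K$ we have $c(a,t)=0$, so (1) follows from \eqref{ucircle}.

Since $u_*=\sum_JV_J$, the mean value theorem and \eqref{summable} give
\[
\|u_h(t)-u_*\|_{C^k}\leq C\sum_J\|V_J\|_{k+1}|c_J(t)|\leq C_k\sup_a|c(a,t)|.
\]
The supremum is at most $\|h\|_{L^1}$, and it is at most $|\sigma|M(t)$ when $h=\sigma\one_K$. For general $h$ and $\delta>0$, choose a step function $q=\sum_{j=1}^N\sigma_j\one_{E_j}$ with $\|h-q\one_K\|_{L^1}<\delta$. Then
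\[
\sup_a|c(a,t)|\leq\delta+M(t)\sum_{j=1}^N|\sigma_j|.
\]
Letting $|t|\to\infty$ and then $\delta\to0$ completes the proof of (2).

For (3), suppose that $h$ and $\tilde h$ give the same vorticity $\omega$ at $t=0$. Write $c(a)$ and $\tilde c(a)$ for the two families of centers at that time. By \eqref{gradcircle}, $\omega$ is constant on every circle of either family.

Let $J$ be a gap on which $\Omega'\not\equiv0$. We have $r^2Z'=(r^3\Omega')'$, and $\Omega'$ vanishes at an endpoint of $J$. So $Z'(a)\neq0$ for some $a\in J$. At a point $z\in\Gamma_a(0)$ we then have $\nabla\omega(z)\neq0$, and the level set of $\omega$ through $z$ is a single smooth arc near $z$. The circles of the two families through $z$ share an arc, so they coincide. It follows that $\tilde c(a)=c(a)$, and hence $\tilde c=c$ on $J$.

By continuity, $c=\tilde c$ on the closure $S$ of $\{\Omega'\neq0\}$. On each component $E$ of $(0,\infty)\setminus S$ the function $\Omega$ is constant. Thus $|K\cap E|\leq M(t)$ for all $t$, which forces $|K\cap E|=0$. In particular $S$ is nonempty, so $E$ has an endpoint in $S$. Both $c$ and $\tilde c$ are constant on $E$, and therefore they agree there. We conclude that $c=\tilde c$ everywhere, and differentiating in $a$ gives $h=\tilde h$.

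Finally, if $u_h$ is stationary, then (2) shows that $u_h=u_*$. This is the solution that corresponds to the zero function, so $h=0$ by (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmbasic}]
By Proposition \ref{p:cantor}, Theorem \ref{thm:detail} applies to $(\Omega,K)=(\Theta_1,K_1)$, with $M(t)\leq C/\log(2+|t|)$. Take $h=\frac12\one_K$. Both $u_h$ and $u_*$ vanish for $|z|\geq\frac34$. This set is connected, so the pressures can be taken to vanish there too. For $z_0\in D$ and small $\lambda>0$, the field $\lambda u_h((z-z_0)/\lambda,t)$, extended by zero, is the required solution in $D$.
\end{proof}

\subsection{Distance to circular flows and to the Poiseuille flow}

\begin{theorem}\label{thm:distance}
Let $\ep>0$. Let $\bar u=i\bar\Omega(|z|)z$ be a smooth circular flow in a closed disc centered at the origin, or in $\R^2$, and let $\bar\omega$ be its vorticity.
\begin{enumerate}
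\item Suppose that $\bar\Omega$ is constant on some open interval. For every $k$, there is a homoclinic orbit $u$ of a circular flow with $\sup_t\|u(t)-\bar u\|_{C^k}<\ep$.
\item For arbitrary $\bar\Omega$ and $0\leq s<3$, there is a homoclinic orbit of a circular flow with $\sup_t\|\omega(t)-\bar\omega\|_{H^s}<\ep$.
\item For $0\leq s<\frac32$, there is a homoclinic orbit in $\T\times[-1,1]$ whose vorticity stays within $H^s$ distance $\ep$ of the vorticity of the Poiseuille flow $(y^2,0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\bar\Omega$ be constant on $[a_1,a_2]$, where $0<a_1<a_2$ and $a_2$ is less than the radius of the domain. For $\eta>0$ set
\[
\Omega(r)=\bar\Omega(r)+\eta\,\Theta_1\Big(\frac{r-a_1}{a_2-a_1}\Big),\qquad K=a_1+(a_2-a_1)K_1 .
\]
Cut $\Omega$ off beyond $a_2$, so that it has compact support. The pair $(\Omega,K)$ is then admissible, and $M(t)\leq C/\log(2+\eta|t|)$. The solution $u_h$ of Theorem \ref{thm:detail} equals $\bar u$ in an annulus $a_2-\delta<|z|\leq a_2$, and we continue it by $\bar u$ for $|z|>a_2$. It remains to choose $\eta$ small and then $h\neq0$ small. Note that $u-\bar u$ is supported in $|z|\leq a_2$.

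(2) Let $\chi\in C_c^\infty(-2,2)$ be equal to $1$ on $[-1,1]$, and put
\[
w_\delta(z)=i\,\chi(|z|/\delta)\big(\bar\Omega(|z|)-\bar\Omega(0)\big)z .
\]
Since $\bar\Omega(|z|)-\bar\Omega(0)$ is smooth and $O(|z|^2)$, we have $|\nabla^jw_\delta|\leq C_j\delta^{3-j}$. The support has area $O(\delta^2)$, so $\|w_\delta\|_{H^j}\leq C_j\delta^{4-j}$. By interpolation, $\|\curl w_\delta\|_{H^s}\leq C\delta^{3-s}$, which is less than $\ep/2$ for small $\delta$. The circular flow $\bar u-w_\delta$ is rigid for $|z|<\delta$, and we apply (1) to it with $k=4$.

(3) In the same way, the function $y^2\chi(y/\delta)$ has $H^{s+1}$ norm $O(\delta^{3/2-s})$. The steady shear flow $(y^2(1-\chi(y/\delta)),0)$ is at rest in the strip $|y|<\delta$. Let $u$ be a solution from Theorem \ref{thmbasic} supported in this strip, and add $\eta u(z,\eta t)$ to the shear flow. The supports are disjoint, so the sum is a homoclinic orbit. Choose $\delta$ small and then $\eta$ small.
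\end{proof}

The next observation is an instance of the classical stability argument for monotone vortices.

\begin{proposition}\label{p:sharp}
Let $D$ be the unit disc. Let $\bar\omega=\bar Z(|z|)$ be smooth on $\overline D$, with $\bar Z'(r)\leq-\kappa r$ for some $\kappa>0$. If $s>3$, then no smooth circular flow with vorticity sufficiently close to $\bar\omega$ in $H^s$ has a homoclinic orbit.
\end{proposition}

\begin{proof}
Let $\omega_*=Z(|z|)$. Since $H^s\subset C^2$ and $Z'(0)=\bar Z'(0)=0$, we have
\[
|Z'(r)-\bar Z'(r)|\leq Cr\|\omega_*-\bar\omega\|_{H^s}.
\]
So $Z$ is strictly decreasing if this norm is small. Suppose that a smooth solution satisfies $\omega(t)\to\omega_*$ uniformly as $t\to\infty$. The distribution function of $\omega$ and the integral $\int_D|z|^2\omega$ are conserved. Hence each $\omega(t)$ is a rearrangement of $\omega_*$, with the same value of that integral. Among all rearrangements, the radially decreasing one is the only minimizer of $\int_D|z|^2\omega$. Thus $\omega(t)=\omega_*$ for all $t$.
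\end{proof}

\section{Connections in the whole plane}\label{s:plane}

Fix $\zeta\in C_c^\infty(0,1)$ equal to $1$ in a neighborhood of $[\frac14,\frac34]$.

\subsection{Heteroclinic cycles}

\begin{theorem}\label{thm:hetero}
Let $v$ be a smooth compactly supported steady solution in $\R^2$, possibly zero. Let $d\in\C\setminus\{0\}$, $k\geq0$ and $\ep>0$. There are a nonzero steady solution $u_*\in\cS$ with $\|u_*-v\|_k<\ep$ and a solution $u\in C^\infty(\R;\cS)$ such that, in $\cS$,
\[
\lim_{t\to-\infty}u(t)=u_*,\qquad\lim_{t\to+\infty}u(t)=u_*(\cdot-d).
\]
There is also a solution with these two limits exchanged.
\end{theorem}

\begin{proof}
Rotations and the dilations $u\mapsto\lambda u(\cdot/\lambda)$ preserve the equation and act continuously on $\cS$. We may therefore assume that $d=\pi/8$.

Take $m_0$ so large that $\supp v\subset\{|z|<2m_0\}$. Set $\Omega=h=0$ on $[0,2m_0]$. For $m\geq m_0$ and $0\leq s\leq1$, define
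\begin{align*}
\Omega(2m+s)&=-\Omega(2m+1+s)=2^{-m}\big(3\zeta(s)+\Theta_m(s)\big),\\
h(2m+s)&=-h(2m+1+s)=\frac{\one_{K_m}(s)}{2i\,(3+\Theta_m(s))}.
\end{align*}
Let $K$ be the union of the sets $2m+K_m$ and $2m+1+K_m$ over $m\geq m_0$. On $[2m,2m+2]$, the $C^j$ norm of $\Omega$ is at most $C_j2^{-m}m^{5j}$. Hence $(\Omega,K)$ is admissible, and the steady solution
\[
u_*=v+i\Omega(|z|)z
\]
satisfies $\|u_*-v\|_k<\ep$ if $m_0$ is large. Since $|\Theta_m|\leq2$, we have $h\in\cB_K$. Define $c$ by \eqref{defc} with $c_0=0$.

The integral of $h$ over each $[2m,2m+2]$ is zero. So, for integers $N\geq m_0$,
\[
c(2N,t)=\sum_{m\geq N}f_m(t),\qquad f_m(t)=\int_{K_m}\frac{\sin\big(2^{-m}(3+\Theta_m(s))t\big)}{3+\Theta_m(s)}\,ds .
\]
To evaluate $f_m$, take $w\in C_c^\infty(\R)$ with $w(x)=1/(3+x)$ on $[-2,2]$, and write $w(x)=\int\hat w(\xi)e^{ix\xi}d\xi$. By Proposition \ref{p:cantor}(4), for every $\tau\in\R$,
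\[
\Big|\int_{K_m}w(\Theta_m)e^{i\tau\Theta_m}\,ds-\frac18\int_{-1}^1w(x)e^{i\tau x}\,dx\Big|\leq\frac{5\|\hat w\|_{L^1}}{4m^2}.
\]
For fixed $m$, both integrals tend to zero as $|\tau|\to\infty$. For the first one this follows from Proposition \ref{p:cantor}(3) and dominated convergence in $\xi$. Now multiply by $e^{3i\tau}$, put $\tau=2^{-m}t$ and take imaginary parts. We get
\[
f_m(t)=\frac18\int_{2^{1-m}}^{2^{2-m}}\frac{\sin\nu t}{\nu}\,d\nu+e_m(t),\qquad |e_m(t)|\leq\frac C{m^2},\qquad\lim_{|t|\to\infty}e_m(t)=0 .
\]
Summing over $m\geq N$ gives
\[
c(2N,t)=\frac18\int_0^{2^{2-N}t}\frac{\sin x}{x}\,dx+\sum_{m\geq N}e_m(t).
\]
This is bounded in $t$, and it tends to $\pm\pi/16$ as $t\to\pm\infty$.

For any $a\geq0$, choose $N\geq m_0$ with $2N\geq a$. The difference
\[
c(a,t)-c(2N,t)=\int_a^{2N}he^{i\Omega t}\,ds
\]
is bounded and involves finitely many of the sets $K_m$. It tends to zero by Proposition \ref{p:cantor}(3) and approximation of $h$ by step functions, as in the proof of Theorem \ref{thm:detail}. Thus $c(0,\cdot)$ is bounded, and
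\[
\lim_{t\to\pm\infty}c(a,t)=\pm\frac{\pi}{16}\qquad\text{for every }a\geq0.
\]

Let $u$ be the solution of Proposition \ref{p:solution} that carries $v$ in its center. By \eqref{cgrowth} and Lemma \ref{l:reg}(2), $u(t)\to u_*(\cdot\mp\pi/16)$ in $\cS$ as $t\to\pm\infty$. So $u(z-\pi/16,t)$ is the required connection. Replacing $h$ by $-h$ changes the sign of $c$ and gives the opposite one.
\end{proof}

\subsection{A recurrent orbit that is not precompact}

Here we choose the frequencies as in Edelstein's example of an affine isometry with an unbounded recurrent orbit \cite{Ed}.

\begin{theorem}\label{thm:recurrent}
There are a solution $u\in C^\infty(\R;\cS)$ and times $t_n\to\infty$ such that $u(t_n)\to u(0)$ in $\cS$, while $\{\omega(t)\}_{t\geq0}$ is not precompact in $L^2(\R^2)$.
\end{theorem}

\begin{proof}
Set $\Omega=0$ on $[0,1]$, and $\Omega(m+s)=\zeta(s)/m!$ for $m\geq1$ and $0\leq s\leq1$. Let $K=\bigcup_{m\geq1}[m+\frac14,m+\frac34]$, $h=\frac12\one_K$ and $c_0=0$. The pair $(\Omega,K)$ is admissible, and we let $u$ be the solution \eqref{defu}. For $t_n=2\pi\,n!$, formula \eqref{defc} gives
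\[
\sup_a|c(a,t_n)-c(a,0)|\leq\frac\pi2\sum_{m>n}\frac{n!}{m!}\longrightarrow0 .
\]
By Lemma \ref{l:reg}(2), $u(t_n)\to u(0)$ in $\cS$. On the other hand,
\[
\operatorname{Re}\big(c(0,0)-c(0,t)\big)=\frac14\sum_{m\geq1}\big(1-\cos(t/m!)\big)
\]
has average at least $n/4$ on $[0,t_n]$. Hence there are times $\tau_n\geq0$ with $|c(0,\tau_n)|\to\infty$. By \eqref{propc}, $|c_J(\tau_n)|\to\infty$ for every gap $J$. Since $\sum_J\|\curl V_J\|_{L^2}<\infty$, it follows that $\omega(\tau_n)\rightharpoonup0$ in $L^2$. The $L^2$ norm of $\omega$ is conserved, and it is nonzero by \eqref{gradcircle}. So no subsequence of $\omega(\tau_n)$ converges strongly.
\end{proof}

\begin{remark}
In this example $\omega(0)$ is a limit point of its own forward orbit and generates an orbit that is not precompact. Compactness is lost by translation, not by mixing, so the example says nothing about bounded domains.
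\end{remark}

\end{document}
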